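\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Positronium Negative Ion Has Exactly One Bound State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two particles of mass $m$ and charge $-e$ together with a
particle of mass $M$ and charge $+e$, interacting through Coulomb forces.
We prove that for $m\le M$ the Hamiltonian of the relative motion has exactly
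one eigenvalue below its essential spectrum. This was shown by Hill in 1977
for $m/M\le0.2101$. Our result includes the equal-mass case, and thus
confirms that the positronium negative ion has no excited bound state.
\end{abstract}

\section{Main result}\label{sec:main}

A three-body Coulomb ion consists of two particles of mass $m$ and charge
$-e$, which we call electrons, and a third particle of mass $M$ and charge
$+e$. Let $x_1,x_2\in\R^3$ be the positions of the electrons relative to the
third particle. We measure lengths and energies in the Bohr radius and the
Rydberg energy of the neutral two-body atom. With the center of mass removed,
the Hamiltonian is
\begin{equation}\label{eq:model}
 H_\gamma=-\Delta_1-\Delta_2-2\gamma\,\nabla_1\cdot\nabla_2
 -\frac2{|x_1|}-\frac2{|x_2|}+\frac2{|x_1-x_2|},
 \qquad \gamma=\frac m{m+M}.
\end{equation}
For $0\le\gamma<1$ it is self-adjoint on $L^2(\R^6)$, with form domain
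$H^1(\R^6)$. We impose no permutation symmetry. The term proportional to
$\gamma$ is the mass polarization. The value $\gamma=0$ describes
$\mathrm H^-$ with a fixed nucleus, and $\gamma=1/2$ describes the positronium
negative ion $\mathrm{Ps}^-=(e^+,e^-,e^-)$.

The HVZ theorem \cite[Theorem XIII.17]{RS} gives
\begin{equation}\label{eq:hvz}
 \sigma_{\mathrm{ess}}(H_\gamma)=[-1,\infty).
\end{equation}
By a \emph{bound state} we mean an eigenfunction with eigenvalue below $-1$.
It is known \cite{Hill2} that
\begin{equation}\label{eq:exist}
 E_\gamma:=\inf\sigma(H_\gamma)<-1\qquad\text{for all } 0\le\gamma<1,
\end{equation}
so a bound state always exists. For $\mathrm{Ps}^-$ this goes back to Wheeler
\cite{Wheeler} and Hylleraas \cite{Hylleraas}, and the ion was observed by
Mills \cite{Mills}.

Hill proved that there is no second bound state for $\gamma=0$ \cite{Hill1},
and more generally for $m/M\le0.2101$ \cite{Hill2}. To our knowledge, this
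range has not been enlarged since. The same conclusion has long been expected
for $\mathrm{Ps}^-$, but the evidence has been numerical; see
\cite[Section III]{ARV} and the recent computations in \cite{Belov}. The
following theorem covers all ratios $m/M\le1$.

\begin{theorem}\label{thm:main}
For $0\le\gamma\le1/2$,
\begin{equation}
 \sigma(H_\gamma)\cap(-\infty,-1)=\{E_\gamma\},
\end{equation}
and $E_\gamma$ is a simple eigenvalue. Its eigenfunction is rotation
invariant and symmetric in $x_1,x_2$.
\end{theorem}

In particular, $\mathrm{Ps}^-$ has one bound state with the electrons in a
spin singlet and none with the electrons in a triplet. The theorem also
applies to the ion $(p,\mu^-,\mu^-)$, already covered by Hill, and to every
bulk trion of the two-band effective mass model in which the like charges
are the lighter ones. Monotonicity in the masses extends the upper bound to
non-identical particles.

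\begin{corollary}\label{cor:masses}
Three particles with charges $(+e,-e,-e)$ and masses $(M,m_1,m_2)$, where
$m_1,m_2\le M$, have at most one eigenvalue below the essential spectrum,
counted with multiplicity.
\end{corollary}

Some restriction on the masses is necessary, since the molecular ion
$\mathrm H_2^+$ has many bound states. We do not expect the condition $m\le M$
to be sharp: the computations in \cite{Belov} find no excited state of angular
momentum $0$ or $1$ for $m/M<4.2$. We make no statement about eigenvalues
in $[-1,\infty)$, which do occur for $\mathrm H^-$ \cite{ARV}. Among related
results we mention the recent proof by Liang \cite{Liang} that helium with a
fixed nucleus does not bind a third electron. It also proceeds by completing a
square and reducing to a one-dimensional inequality.\medskip

\noindent\textit{Proof outline.} We do not treat the mass polarization as a
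perturbation. Instead we use the identity
\begin{equation}\label{eq:split}
 H_\gamma=(1-\gamma)H_0+\gamma H_1,
\end{equation}
where $H_1$ is \eqref{eq:model} at $\gamma=1$. In $H_1$ the vector $x_1-x_2$
is conserved, and $H_1$ is bounded below by the potential curve of
$\mathrm H_2^+$. The concavity in the inverse masses behind \eqref{eq:split}
is a familiar tool in stability questions \cite{MRW}, and so is the use of
the Born--Oppenheimer curve as a lower bound \cite{Brattsev,Epstein,ARV}.
Together they bound $H_\gamma+1$ from below by a multiple of
\[
 -\Delta_1-\Delta_2-\frac2{|x_1|}-\frac2{|x_2|}+1+\frac2{w(|x_1-x_2|)}.
\]
This is a fixed-nucleus ion with a weakened repulsion. The threshold is
unchanged, and the mass polarization has disappeared.

We then follow Hill and project the repulsion onto states with one electron in
the hydrogen ground state. This leaves a one-electron form with an exchange
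term. We choose $w$ to be of negative type, so that in the symmetric sector
the unfavorable part of the exchange term has rank one. It is absorbed by a
positive rank-one term coming from the overlap of the two scattering channels.
For nonzero angular momentum the exchange term is controlled by the centrifugal
barrier. For antisymmetric states of zero angular momentum, we use the odd
curve of $\mathrm H_2^+$ and the vanishing of the wave function at
$|x_1|=|x_2|$. All resulting radial inequalities have explicit supersolutions.

The only numerical input is Table~\ref{tab}, which enters the lower bound on
the two curves. Each of its entries is obtained by a few arithmetic operations
with rational numbers.

\section{Reduction to a one-electron form}\label{sec:reduction}

We write $h=-\Delta-2/|x|$ and $\phi(x)=\pi^{-1/2}e^{-|x|}$. Recall that
$h\phi=-\phi$ and that $h\ge-1/4$ on $\phi^\perp$. The operator $H_\gamma$
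commutes with simultaneous rotations and with the exchange
$x_1\leftrightarrow x_2$. It is therefore reduced by the decomposition
\begin{equation}\label{eq:sectors}
 L^2(\R^6)=\HH_{\mathrm s}\oplus\HH_{\mathrm a}\oplus\HH_\perp ,
\end{equation}
where $\HH_{\mathrm s}$ and $\HH_{\mathrm a}$ consist of the rotation invariant
functions that are symmetric and antisymmetric, respectively. Rotation
invariant functions depend only on $|x_1|$, $|x_2|$ and $|x_1-x_2|$.
Operator inequalities are meant in the sense of quadratic forms.\medskip

\noindent\textit{Removing the mass polarization.} For $z\in\R^3$ with $|z|=d$,
consider the two-center operator
\begin{equation}\label{eq:twocenter}
 \mathsf h_z=-\Delta_y-\frac2{|y+z/2|}-\frac2{|y-z/2|}
\end{equation}
on $L^2(\R^3)$. Let $e_+(d)$ and $e_-(d)$ be the bottom of its spectrum on
functions that are even and odd, respectively, under reflection in the plane
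$z^\perp$. The modulus of an odd function is even, so
$e_+(d)=\inf\sigma(\mathsf h_z)$. We set
\begin{equation}
 a=\frac{25}6,\qquad C_+=\frac{625}{162}<3.86,\qquad C_-=1,
\end{equation}
and define
\begin{equation}\label{eq:w}
 w_+(d)=\begin{cases}\frac53d-\frac8{75}d^2,& d\le a,\\[2pt]
 d+C_+/d,& d\ge a,\end{cases}
 \qquad\qquad w_-(d)=d+C_-/d .
\end{equation}
The function $w_+$ is continuously differentiable, and $w_\pm(d)\ge d$.

\begin{proposition}\label{prop:curves}
For all $d>0$,
\begin{equation}\label{eq:curves}
 e_\pm(d)+1+\frac4d\ge\frac2{w_\pm(d)}.
\end{equation}
\end{proposition}

We postpone the proof to Section~\ref{sec:curves}. Let
\begin{equation}
 K_\pm=h_1+h_2+1+\frac2{w_\pm(|x_1-x_2|)},
\end{equation}
where $h_j$ is $h$ acting on $x_j$.

\begin{lemma}\label{lem:comparison}
Let $0\le\gamma\le1/2$. Then $H_\gamma+1\ge(1-\gamma)K_+$ on $L^2(\R^6)$,
and $H_\gamma+1\ge(1-\gamma)K_-$ on $\HH_{\mathrm a}$.
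\end{lemma}

\begin{proof}
In the variables $y=(x_1+x_2)/2$ and $z=x_1-x_2$, we have
$\nabla_1+\nabla_2=\nabla_y$, and hence $H_1=\mathsf h_z+2/|z|$. Reflecting
$y$ in $z^\perp$ exchanges $|x_1|$ and $|x_2|$ and preserves $z$. Functions in
$\HH_{\mathrm a}$ are thus odd under this reflection. With $d=|z|$,
Proposition~\ref{prop:curves} gives $H_1+1\ge2/w_\pm(d)-2/d$ on the respective
spaces. By \eqref{eq:split},
\[
 H_\gamma+1\ge(1-\gamma)K_\pm+(1-2\gamma)\Bigl(\frac2d-\frac2{w_\pm(d)}\Bigr),
\]
and the last term is nonnegative.
\end{proof}

\noindent\textit{Direct and exchange terms.} For $|x|=r$, define
\begin{equation}
 \bar w_\pm(r)=\int w_\pm(|x-x'|)\,\phi(x')^2\dd x' .
\end{equation}
For $g$ with $(1+|x|)^{1/2}g\in L^2(\R^3)$, let
\begin{equation}
 X(g)=\iint\overline{g(x)}\phi(x)\,w_+(|x-x'|)\,g(x')\phi(x')\dd x\dd x',
\end{equation}
and set $\omega=X(\phi)=\ip\phi{\bar w_+\phi}$.

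\begin{lemma}\label{lem:direct}
We have $\bar w_+\ge3/2$, $\omega>2$, and
\begin{equation}\label{eq:wbar-large}
 \bar w_+(r)\le r+\frac{4.86}r,\qquad \bar w_-(r)\le r+\frac2r
 \qquad\text{for all } r>0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:wbar-small}
 \bar w_+(r)\le2.27+0.7\,r\qquad\text{for } 0\le r\le5/2 .
\end{equation}
\end{lemma}

\begin{proof}
An elementary integration gives
\[
 \bar d(r):=\int|x-x'|\,\phi(x')^2\dd x'
 =r+\frac1r-e^{-2r}\Bigl(\frac12+\frac1r\Bigr),
 \qquad \ip\phi{\bar d\,\phi}=\frac{35}{16}.
\]
As an average of convex functions of $x$, the function $\bar d$ is convex and
increasing. It satisfies $\bar d(0)=3/2$, $\bar d(1)<1.8$ and
$\bar d(5/2)<2.9$. The first two claims follow from $w_+(d)\ge d$.

From \eqref{eq:w} we read off
\[
 w_+(d)-d\le\min\Bigl\{\frac{C_+}d,\ \frac d3+\frac{25}{96},\
 \frac{25}{24}\Bigr\}.
\]
By Newton's theorem, the average of $|x-x'|^{-1}$ is at most $1/r$. This proves
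\eqref{eq:wbar-large}. For \eqref{eq:wbar-small}, use
$\bar w_+\le\frac43\bar d+\frac{25}{96}$ on $[0,1]$ and
$\bar w_+\le\bar d+\frac{25}{24}$ on $[1,5/2]$. Both majorants are convex, so it
suffices to compare endpoint values. These are at most $2.261$ and $2.661$ in
the first case, and $2.842$ and $3.942$ in the second. The right side of
\eqref{eq:wbar-small} equals $2.27$, $2.97$ and $4.02$ at $r=0$, $1$ and $5/2$.
\end{proof}

\begin{lemma}\label{lem:exchange}
For all $g$ as above,
\begin{equation}\label{eq:Xrank}
 X(g)\le\omega^{-1}|\ip{\bar w_+\phi}g|^2 .
\end{equation}
If $g$ is orthogonal to all radial functions, then
\begin{equation}\label{eq:Xhardy}
 |X(g)|\le5.2\int\frac{|g(x)|^2}{|x|^2}\dd x .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $w_+$ is of negative type. The function
$B_0(d)=d\,w_+(d)-d^2$ vanishes to second order at $0$. Its second derivative
equals $\frac43(1-2d/a)$ on $(0,a)$ and vanishes for $d>a$. Thus
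\[
 k\int_0^\infty B_0''(d)\sin(kd)\dd d
 =\frac43\Bigl(1+\cos ka-\frac{2\sin ka}{ka}\Bigr)=:S(k).
\]
We apply Parseval's identity for the sine transform to
$B_0(d)=\int_0^d(d-t)B_0''(t)\dd t$, and use
$\int_0^\infty(1-t^{-1}\sin t)\,t^{-2}\dd t=\pi/4$. This gives
\begin{equation}\label{eq:levy}
 w_+(d)=\frac2\pi\int_0^\infty\Bigl(1-\frac{\sin kd}{kd}\Bigr)
 \frac{2+S(k)}{k^2}\dd k .
\end{equation}
The bracket in $S(k)$ is at least $-1$ for $ka\le\pi/2$, and at least $-4/\pi$
otherwise. Hence $2+S>0$. Since $\sin(k|x|)/(k|x|)$ is positive definite on
$\R^3$, we conclude that $X(g)\le0$ whenever $\ip\phi g=0$. For general $g$,
apply this to $g-\kappa\phi$ with $\kappa=\ip\phi g$. It follows that
\[
 X(g)\le2\operatorname{Re}\bigl(\bar\kappa\ip{\bar w_+\phi}g\bigr)
 -\omega|\kappa|^2,
\]
which implies \eqref{eq:Xrank}.

For \eqref{eq:Xhardy}, let $r=|x|$, $r'=|x'|$, and let $\theta$ be the angle
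between $x$ and $x'$. We expand
$w_+(|x-x'|)=\sum_\ell(2\ell+1)W_\ell(r,r')P_\ell(\cos\theta)$ in Legendre
polynomials. Since $|w_+'|\le5/3$ and
$\bigl|\partial_\theta|x-x'|\bigr|\le\min\{r,r'\}$,
\[
 \sum_\ell(2\ell+1)\ell(\ell+1)W_\ell^2
 =\frac12\int_0^\pi|\partial_\theta w_+(|x-x'|)|^2\sin\theta\dd\theta
 \le\frac{25}9\,rr' .
\]
In particular, $|W_\ell|\le\frac5{3\sqrt6}\sqrt{rr'}$ for $\ell\ge1$. Write
$g=\sum_{\ell\ge1}\sum_\mu r^{-1}G_{\ell\mu}(r)Y_{\ell\mu}$. By the addition
theorem,
\[
 X(g)=4\sum_{\ell,\mu}\iint\overline{G_{\ell\mu}(r)}\,G_{\ell\mu}(r')\,
 rr'e^{-r-r'}W_\ell(r,r')\dd r\dd r' .
\]
The Cauchy--Schwarz inequality and $\int_0^\infty r^5e^{-2r}\dd r=15/8$ now
yield \eqref{eq:Xhardy}, with the constant
$4\cdot\frac5{3\sqrt6}\cdot\frac{15}8<5.2$.
\end{proof}

\noindent\textit{The projection bound.} The next lemma is a variational form of
the lower bound used by Hill \cite{Hill1,Hill2}, which in turn builds on the
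method of Bazley and Fox \cite{BazleyFox}.

\begin{lemma}\label{lem:projection}
Let $\psi\in H^1(\R^6)$ satisfy $\psi(x_2,x_1)=\eps\,\psi(x_1,x_2)$ with
$\eps=\pm1$, and set
\begin{equation}\label{eq:F}
 F(x)=\int\phi(x')\psi(x',x)\dd x',\qquad c=\ip\phi F .
\end{equation}
Then $F\in H^1(\R^3)$, and for every $g$ with $(1+|x|)^{1/2}g\in L^2$,
\begin{equation}\label{eq:projection}
 \ip\psi{K_+\psi}\ge2\ip F{hF}+|c|^2+4\operatorname{Re}\ip gF
 -\ip g{\bar w_+g}-\eps X(g).
\end{equation}
\end{lemma}

\begin{proof}
Let $P_j$ be the projection onto $\phi$ in the variable $x_j$. These
projections commute with $h_1+h_2+1$, and
\[
 1=P_1+P_2-P_1P_2+(1-P_1)(1-P_2).
\]
On the range of the last term, $h_1+h_2+1\ge1/2$. The vectors $P_1\psi$ and
$P_2\psi$ each contribute $\ip F{hF}$, while $P_1P_2\psi$ has energy $-|c|^2$.
Hence
\[
 \ip\psi{(h_1+h_2+1)\psi}\ge2\ip F{hF}+|c|^2 .
\]
For the repulsion, we integrate the pointwise inequality
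\[
 \frac2{w_+}|\psi|^2\ge2\operatorname{Re}(\bar\zeta\psi)-\frac{w_+}2|\zeta|^2,
 \qquad \zeta=\phi\otimes g+\eps\,g\otimes\phi .
\]
Since $\ip\zeta\psi=2\ip gF$ and
$\int w_+|\zeta|^2=2\ip g{\bar w_+g}+2\eps X(g)$, the claim follows.
\end{proof}

\section{The three sectors and proof of the main result}\label{sec:sectors}

We treat the sectors in \eqref{eq:sectors} one at a time. In each case we
arrive at a radial inequality, which we verify by exhibiting a positive
supersolution; see Lemma~\ref{lem:super} in the appendix. We shall use twice
that, for $\rho>0$,
\begin{equation}\label{eq:vrho}
 v_\rho(r)=\Bigl(1-\frac\rho r\Bigr)e^{-\rho/r}
 \qquad\text{satisfies}\qquad
 -v_\rho''=\Bigl(\frac{4\rho}{r^3}-\frac{\rho^2}{r^4}\Bigr)v_\rho .
\end{equation}

\begin{lemma}\label{lem:perp}
We have $K_+\ge0$ on $\HH_\perp$.
\end{lemma}

\begin{proof}
We may assume that $\psi\in\HH_\perp\cap H^1$ is symmetric or antisymmetric.
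The function $F$ in \eqref{eq:F} is then orthogonal to all radial functions.
Let $N(r)=r+5/r$, so that $N\ge\bar w_+$ and $N^2\ge20$. We take $g=2F/N$ in
\eqref{eq:projection}. Since $|g|^2\le|F|^2/5$, the bound \eqref{eq:Xhardy} gives
\[
 \frac12\ip\psi{K_+\psi}\ge
 \Bigl\langle F,\Bigl(-\Delta-\frac{10}{r(r^2+5)}-\frac{0.52}{r^2}\Bigr)F
 \Bigr\rangle .
\]
The centrifugal term is at least $2/r^2$ in every partial wave of $F$. It is
therefore enough to prove that
\begin{equation}\label{eq:pwave}
 -\partial_r^2+\frac{1.44}{r^2}-\frac{10}{r(r^2+5)}\ge0
 \qquad\text{on } H_0^1(0,\infty).
\end{equation}
The function $v=r^{9/5}(r+\sqrt5)^{-13/5}$ satisfies
\[
 -\frac{v''}v=\frac{9.36\sqrt5}{r(r+\sqrt5)^2}-\frac{1.44}{r^2}.
\]
Since $(r+\sqrt5)^2\le2(r^2+5)$ and $9.36\sqrt5>20$, it is a supersolution for
\eqref{eq:pwave}.
\end{proof}

\begin{lemma}\label{lem:singlet}
Let $\psi\in\HH_{\mathrm s}\cap H^1$. If the radial function $F$ in
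\eqref{eq:F} vanishes at $r=5/2$, then $\ip\psi{K_+\psi}\ge0$.
\end{lemma}

\begin{proof}
In \eqref{eq:projection} we choose $g=2F/\bar w_+-c\,\phi/\omega$. Then
$\ip{\bar w_+\phi}g=c$, so $X(g)\le|c|^2/\omega$ by \eqref{eq:Xrank}.
Completing the square,
\[
 4\operatorname{Re}\ip gF-\ip g{\bar w_+g}
 =4\ip F{\bar w_+^{-1}F}-|c|^2/\omega .
\]
Consequently,
\begin{equation}\label{eq:singlet}
 \ip\psi{K_+\psi}\ge2\Bigl\langle F,\Bigl(h+\frac2{\bar w_+}\Bigr)F\Bigr\rangle
 +\Bigl(1-\frac2\omega\Bigr)|c|^2 .
\end{equation}
The last term is nonnegative because $\omega>2$. The function $rF(r)$ belongs to
$H_0^1$ on each of the intervals $(0,5/2)$ and $(5/2,\infty)$. It remains to
find a positive supersolution for $-\partial_r^2-2/r+2/\bar w_+$ on each of them.

On $(0,5/2)$, the function $v=r(5-2r)(r+5)^{-3}$ satisfies
\[
 -\frac{v''}v=\frac2r-\frac{2(r+11)}{(r+5)^2}.
\]
This is at least $2/r-2/\bar w_+$ by \eqref{eq:wbar-small}, since
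\[
 (r+5)^2-(r+11)(2.27+0.7r)=0.03+0.03\,r+0.3\,r^2>0 .
\]

On $(5/2,\infty)$ we use \eqref{eq:vrho} with $\rho=5/2$. Let $t=1/r\le2/5$. By
\eqref{eq:wbar-large}, we have $2/r-2/\bar w_+\le9.72\,t^3/(1+4.86\,t^2)$, while
$-v_\rho''/v_\rho=t^3(10-6.25\,t)$. The required inequality follows from
\[
 (10-6.25\,t)(1+4.86\,t^2)-9.72\ge0.28-6.25\,t+36.45\,t^2>0 .
\]
Here we used $10-6.25\,t\ge7.5$, and the last polynomial has negative
discriminant.
\end{proof}

\begin{lemma}\label{lem:triplet}
We have $K_-\ge0$ on $\HH_{\mathrm a}$.
\end{lemma}

\begin{proof}
By density, let $\psi\in\HH_{\mathrm a}$ be smooth and compactly supported. It
vanishes for $|x_1|=|x_2|$. Hence $\chi=\psi\,\mathbf 1_{\{|x_1|<|x_2|\}}$
belongs to $H^1(\R^6)$, and $\ip\psi{K_-\psi}=2\ip\chi{K_-\chi}$.

Fix $x_2$ with $|x_2|=r$. The function $f=\chi(\cdot,x_2)$ belongs to $H_0^1$ of
the ball of radius $r$. We claim that
\begin{equation}\label{eq:fiber}
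 \Bigl\langle f,\Bigl(h+1+\frac2{w_-(|\cdot-x_2|)}-\frac2r\Bigr)f\Bigr\rangle
 \ge V(r)\|f\|^2,
 \qquad
 V(r)=\begin{cases}\dfrac{9.8}{r^2}-\dfrac{7.4}r+1,& r\le2,\\[8pt]
 -\dfrac4{r(r^2+2)},& r>2.\end{cases}
\end{equation}
Let $\mu(r)$ be the lowest Dirichlet eigenvalue of $h$ in this ball. By scaling,
$r^2\mu(r)$ is the lowest Dirichlet eigenvalue of $-\Delta-2r/|x|$ in the unit
ball, and is thus concave in $r$. At $r=0$ it equals $\pi^2>9.8$. At $r=2$ it
equals $-1$, since $(2-|x|)e^{-|x|/2}$ is a positive eigenfunction of $h$ in the
ball of radius $2$, with eigenvalue $-1/4$. Therefore $r^2\mu(r)\ge9.8-5.4\,r$
on $(0,2]$. Dropping the repulsion gives \eqref{eq:fiber} for $r\le2$.

For $r>2$, we use the spectral gap of $h$ and the Cauchy--Schwarz inequality,
\[
 \ip f{(h+1)f}\ge\frac34\bigl(\|f\|^2-|\ip\phi f|^2\bigr),\qquad
 \int\frac{2\,|f(x)|^2}{w_-(|x-x_2|)}\dd x\ge\frac{2\,|\ip\phi f|^2}{\bar w_-(r)} .
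\]
By \eqref{eq:wbar-large}, $2/\bar w_-(r)\ge2r/(r^2+2)$, and the latter is smaller
than $3/4$. Adding the two bounds completes the proof of \eqref{eq:fiber}.

We are left with showing that $-\partial_r^2+V\ge0$ on $H_0^1(0,\infty)$. Let
$v=r^{18/5}e^{-r}$ on $(0,2]$, and extend it continuously by a multiple of
$v_\rho$ with $\rho=1.02$. For $r<2$,
\[
 V-\frac{v''}v=\frac{0.44-0.2\,r}{r^2}>0 .
\]
At $r=2$, the logarithmic derivative of $v$ jumps down from $0.8$ to
$\rho(4-\rho)/(8-4\rho)<0.78$. For $r>2$ and $t=1/r$, the inequality
$-v''/v\ge-V$ follows from
\[
 (4.08-1.0404\,t)(1+2t^2)-4\ge0.08-1.05\,t+7t^2>0 .
\]
Thus $v$ is a positive supersolution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:comparison}, \ref{lem:perp} and \ref{lem:triplet}, we have
$H_\gamma\ge-1$ on $\HH_\perp\oplus\HH_{\mathrm a}$. By
Lemmas~\ref{lem:comparison} and \ref{lem:singlet}, the same bound holds on a
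subspace of codimension one in the form domain $\HH_{\mathrm s}\cap H^1$. The
spectral subspace of $H_\gamma$ for $(-\infty,-1)$ is therefore contained in
$\HH_{\mathrm s}$ and has dimension at most one. By \eqref{eq:exist}, its
dimension is exactly one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:masses}]
Assume that $m_2\le m_1$. Raising $m_2$ to $m_1$ decreases the kinetic energy.
It does not change the bottom of the essential spectrum, which is the ground
state energy of the atom with masses $M$ and $m_1$. The claim follows from
Theorem~\ref{thm:main} and the min-max principle.
\end{proof}

\section{Proof of Proposition~\ref{prop:curves}}\label{sec:curves}

We set
\begin{equation}
 \Pi_\pm(d)=-d^2e_\pm(d),\qquad
 B_\pm(d)=d-\frac{d^2}{w_\pm(d)},\qquad
 \Theta_\pm(d)=d^2+2d+2B_\pm(d).
\end{equation}
Then \eqref{eq:curves} is equivalent to $\Pi_\pm\le\Theta_\pm$. Note that
$B_\pm\ge0$, and that
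\begin{equation}\label{eq:B}
 B_\pm(d)=\frac{C_\pm d}{d^2+C_\pm},
\end{equation}
for $d\ge a$ in the even case and for all $d$ in the odd case. We first reduce the
problem to a bound on an angular eigenvalue. Large $d$ is then treated with
supersolutions. The remaining compact range is covered by interpolating between
finitely many points.

\subsection{Separation of variables}

For $p>0$, let
\begin{equation}
 L_p=-\partial_\eta(1-\eta^2)\partial_\eta+p^2(1-\eta^2)
\end{equation}
on $L^2(-1,1)$, defined through its quadratic form. Denote by $\lambda_+(p)$ and
$\lambda_-(p)$ its lowest eigenvalue on even and odd functions, respectively. For
$p\le d\le2p$, define
\begin{equation}\label{eq:Lambda}
 \Lambda(p,d)=s(1+2p)+\frac{s^2}{4p},\qquad s=\frac dp-1\in[0,1].
\end{equation}
We shall use a shifted version of the prefactor in Jaff\'e's expansion
\cite{Jaffe}. For $Y(x)=(x+\beta)^se^{-px}$ with arbitrary real $s$ and $p$,
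differentiation gives
\begin{multline}\label{eq:local}
 \frac{((x^2-1)Y')'}Y-p^2(x^2-1)+2p(1+s)x\\
 =s(1+s+2p\beta)-\frac{2s\,[s\beta-p(1-\beta^2)]}{x+\beta}
 +\frac{s(1-s)(1-\beta^2)}{(x+\beta)^2}.
\end{multline}

\begin{lemma}\label{lem:separation}
If $p\le d\le2p$ and $\Lambda(p,d)\le\lambda_\pm(p)$, then $\Pi_\pm(d)\le4p^2$.
\end{lemma}

\begin{proof}
We use the spheroidal coordinates $\xi=(r_1+r_2)/d\ge1$ and
$\eta=(r_1-r_2)/d\in[-1,1]$, where $r_{1,2}=|y\pm z/2|$. The reflection in
$z^\perp$ is $\eta\mapsto-\eta$. After dropping the nonnegative azimuthal kinetic
energy, the quadratic form of $\mathsf h_z+4p^2/d^2$ becomes $d/2$ times that of
\[
 T+L_p,\qquad T=-\partial_\xi(\xi^2-1)\partial_\xi+p^2(\xi^2-1)-2d\xi,
\]
with respect to the flat measure in $\xi$, $\eta$ and the azimuth. It suffices to
show that $T\ge-\Lambda(p,d)$.

Let $u=s/(4p)$ and $\beta=(1-u)/(1+u)$. Since $d=p(1+s)$, the expression
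\eqref{eq:local} equals $-TY/Y$. It is a convex function of $1/(\xi+\beta)$, and is
thus bounded above by the larger of its values at $\xi=1$ and $\xi=\infty$. These are
\[
 s(1+2p+u)\qquad\text{and}\qquad s\Bigl(1+2p+\frac{su}{1+u}\Bigr).
\]
Both are at most $\Lambda(p,d)$, and the claim follows from \eqref{eq:gsr}.
\end{proof}

Taking $p=d$ gives $\Pi_\pm(d)\le4d^2$. Since $\Theta_\pm(d)\ge d^2+2d$, this
already proves the proposition for $d\le2/3$.

\subsection{Large distances}

\begin{lemma}\label{lem:angular}
Let $p\ge5$, and set $u=1/(4p-7)$ and $\tau=\frac{13}3\,p\,e^{2-3p/2}$. Then
\begin{equation}
 \lambda_-(p)\ge2p-1-u,\qquad \lambda_+(p)\ge2p-1-u-\tau .
\end{equation}
\end{lemma}

\begin{proof}
By parity, we may work on $[0,1]$. Let $\beta=(1-u)/(1+u)$ and
$Y_0=\beta e^{p\eta}/(\eta+\beta)$. Replacing $(s,p)$ by $(-1,-p)$ in
\eqref{eq:local} shows that $L_pY_0/Y_0$ is a concave function of $1/(\eta+\beta)$.
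At $\eta=1$ it equals $2p-1-u$. At $\eta=0$ it equals
\[
 \frac{2p}\beta-\frac2{\beta^2}=2p-1-u+\frac{u(1-10u+u^2)}{(1-u)^2},
\]
where we used $4pu=1+7u$. The last fraction is positive because $u\le1/13$. Hence
$L_pY_0\ge(2p-1-u)Y_0$ on $[0,1]$. Odd functions vanish at $0$, so \eqref{eq:gsr}
gives the first bound.

For even functions, we need a supersolution with $Y'(0)\le0$. We take
$Y=Y_0+2e^{-p\eta/2}$, for which $Y'(0)=-1/\beta$. With $\lambda=2p-1-u-\tau$,
\[
 (L_p-\lambda)Y\ge\tau Y_0-2n(\eta)\,e^{-p\eta/2},\qquad
 n(\eta)=2p-1+p\eta-\tfrac34p^2(1-\eta^2).
\]
The function $n$ is increasing and convex on $[0,1]$, with $n(1-2/p)=0$ and
$n(1)<3p$. We thus only need to consider $\eta=1-2\theta/p$ with $0\le\theta\le1$,
where $n(\eta)\le3p(1-\theta)$. Using
$Y_0\ge\frac{1-u}2e^{p\eta}\ge\frac6{13}e^{p\eta}$, we find
\[
 \frac{2n(\eta)e^{-p\eta/2}}{Y_0(\eta)}
 \le13\,p\,e^{-3p/2}(1-\theta)e^{3\theta}\le\tau .
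\]
Hence $(L_p-\lambda)Y\ge0$, and \eqref{eq:gsr} gives the second bound.
\end{proof}

\begin{lemma}\label{lem:large}
We have $\Pi_+(d)\le\Theta_+(d)$ for $d\ge10.039$, and $\Pi_-(d)\le\Theta_-(d)$ for
$d\ge9.052$.
\end{lemma}

\begin{proof}
Define $q=2p=\Theta_\pm(d)^{1/2}$, and abbreviate $B=B_\pm(d)$ and $C=C_\pm$. In the
stated ranges, $\Theta_\pm$ is increasing by \eqref{eq:B}. Evaluating it at the left
endpoints gives $p\ge11/2$ in the even case and $p\ge5$ in the odd case. Moreover,
$0\le2B\le1$.

Let $t=q-d$. From $(d+1)^2=q^2+1-2B$ we obtain $1-\frac1{2q}\le t\le1$. Hence
$s=1-2t/q$ satisfies $0\le s\le(1-1/q)^2$. As $q\ge10$, it follows that
\[
 t^2\ge1-\frac1q,\qquad \frac{s^2}2\le\frac12-\frac{1.7}q,\qquad
 qu=\frac q{2q-7}\le\frac12+\frac{2.7}q .
\]
Inserting \eqref{eq:Lambda} and using $q^2=d^2+2d+2B$, we get
\[
 q\bigl(2p-1-u-\Lambda(p,d)\bigr)=t^2+2B-\frac{s^2}2-qu\ge2B-\frac2q .
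\]
Since $dt\ge C$, formula \eqref{eq:B} implies $Bq\ge C$. Therefore
\[
 2p-1-u-\Lambda(p,d)\ge\frac{2(C-1)}{q^2}.
\]
In the odd case the right side vanishes. In the even case it exceeds $\tau$, because
$2(C_+-1)>5.7$, while $q^2\tau=\frac{52}3p^3e^{2-3p/2}<5.6$ for $p\ge11/2$. In both
cases Lemma~\ref{lem:angular} gives $\Lambda(p,d)\le\lambda_\pm(p)$, and
Lemma~\ref{lem:separation} applies.
\end{proof}

\subsection{Intermediate distances}

\begin{lemma}\label{lem:interpolation}
Let $0<d_1<d_2$ and $R_1,R_2\ge0$ satisfy $d_2-d_1\le R_1+R_2$. If
$\Theta_\pm(d_j)-\Pi_\pm(d_j)\ge\frac{17}{16}R_j^2$ for $j=1,2$, then
$\Pi_\pm\le\Theta_\pm$ on $[d_1,d_2]$.
\end{lemma}

\begin{proof}
After rescaling $y$ by $d$, the operator $d^2\mathsf h_z$ is an affine function of
$d$. Hence $\Pi_\pm$ is convex.

Next, $B_\pm$ is continuously differentiable, and we claim that $B_\pm''\le1/16$.
For $d<a$, the function $d^2/w_+=d/(\frac53-\frac8{75}d)$ is convex, so $B_+''\le0$.
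Where \eqref{eq:B} holds, let $x=C_\pm^{-1/2}d$. Then
\[
 B_\pm''=C_\pm^{-1/2}\,\frac{2x(x^2-3)}{(x^2+1)^3}\le\frac1{16},
\]
since $2x\le x^2+1$ and $16(x^2-3)\le(x^2+1)^2$.

Thus $\Theta_\pm-\Pi_\pm-\frac{17}{16}d^2$ is concave. At
$d=(1-\theta)d_1+\theta d_2$, this gives
\[
 \tfrac{16}{17}(\Theta_\pm-\Pi_\pm)
 \ge(1-\theta)R_1^2+\theta R_2^2-\theta(1-\theta)(R_1+R_2)^2
 =\bigl((1-\theta)R_1-\theta R_2\bigr)^2\ge0 .\qedhere
\]
\end{proof}

To bound $\lambda_\pm(p)$ at individual points, we use the basis of normalized
Legendre polynomials. In this basis, $L_p$ couples the degree $\ell$ only to $\ell$
and $\ell\pm2$. The diagonal entries are $\ell(\ell+1)+p^2\alpha_\ell$, and the
square of the entry between $\ell$ and $\ell+2$ is $p^4\beta_\ell$, where
\begin{equation}
 \alpha_\ell=\frac{2(\ell^2+\ell-1)}{(2\ell-1)(2\ell+3)},\qquad
 \beta_\ell=\frac{(\ell+1)^2(\ell+2)^2}{(2\ell+1)(2\ell+3)^2(2\ell+5)}.
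\end{equation}
Given $\lambda$, we set $D_8=72-\lambda$ and $D_9=90-\lambda$, and recursively
\begin{equation}\label{eq:pivots}
 D_\ell=\ell(\ell+1)+p^2\alpha_\ell-\lambda-\frac{p^4\beta_\ell}{D_{\ell+2}},
 \qquad \ell=7,6,\dots,0 .
\end{equation}

\begin{lemma}\label{lem:pivots}
If $D_0,D_2,\dots,D_8$ are positive, then $\lambda_+(p)\ge\lambda$. If
$D_1,D_3,\dots,D_9$ are positive, then $\lambda_-(p)\ge\lambda$.
\end{lemma}

\begin{proof}
The compression of $L_p$ to degrees at least $\ell$ is bounded below by
$\ell(\ell+1)$. In the even case, we may therefore replace the block of $L_p-\lambda$
with degrees at least $8$ by $D_8$ times the identity. This only lowers the operator.
The numbers $D_6,\dots,D_0$ are the successive Schur complements of the resulting
tridiagonal matrix, which is thus positive. The odd case is the same.
\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{lllllll}
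\hline
\multicolumn{7}{c}{Even case}\\
$p$ & $d$ & $\lambda$ & $D_2$ & $D_0$ & $\Theta_+(d)-4p^2$ & $R$\\
\hline
1   & 1.21   & 0.65  & 5.822 & 0.0014 & 0.730 & 0.82\\
1.6 & 2.2    & 1.6   & 5.597 & 0.0025 & 0.327 & 0.55\\
2   & 2.95   & 2.404 & 5.447 & 0.0015 & 0.138 & 0.36\\
2.3 & 3.544  & 3.061 & 5.364 & 0.0019 & 0.075 & 0.26\\
2.5 & 3.95   & 3.514 & 5.331 & 0.0013 & 0.058 & 0.23\\
2.7 & 4.36   & 3.97  & 5.323 & 0.0026 & 0.040 & 0.19\\
2.9 & 4.773  & 4.428 & 5.341 & 0.0016 & 0.070 & 0.25\\
3.2 & 5.392  & 5.106 & 5.424 & 0.0022 & 0.161 & 0.38\\
3.6 & 6.213  & 5.99  & 5.637 & 0.0015 & 0.316 & 0.54\\
4.2 & 7.432  & 7.269 & 6.162 & 0.0025 & 0.509 & 0.69\\
4.8 & 8.638  & 8.51  & 6.892 & 0.0043 & 0.580 & 0.73\\
5.5 & 10.039 & 9.935 & 7.951 & 0.0027 & 0.599 & 0.75\\
\hline
\multicolumn{7}{c}{Odd case}\\
$p$ & $d$ & $\lambda$ & $D_3$ & $D_1$ & $\Theta_-(d)-4p^2$ & $R$\\
\hline
1   & 1.7   & 2.3   & 10.186 & 0.0932 & 3.164 & 1.7\\
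2.7 & 4.612 & 4.579 & 10.867 & 0.0016 & 1.748 & 1.28\\
3.8 & 6.693 & 6.586 & 12.032 & 0.0017 & 0.714 & 0.81\\
4.5 & 8.064 & 7.955 & 13.113 & 0.0007 & 0.400 & 0.61\\
5   & 9.052 & 8.948 & 14.051 & 0.0019 & 0.260 & 0.49\\
\hline
\end{tabular}
\caption{The values of $p$, $d$, $\lambda$ and $R$ are exact. The other three
columns are rounded down. In every row, the numbers $D_\ell$ with $\ell\ge4$ and the
relevant parity exceed $19$.}\label{tab}
\end{table}

\begin{proof}[Proof of Proposition~\ref{prop:curves}]
In each row of Table~\ref{tab}, we have $p\le d\le2p$, and \eqref{eq:Lambda} gives
$\Lambda(p,d)\le\lambda$. The numbers \eqref{eq:pivots} of the relevant parity are
positive, so $\lambda\le\lambda_\pm(p)$ by Lemma~\ref{lem:pivots}.
Lemma~\ref{lem:separation} and the last two columns then yield
\[
 \Theta_\pm(d)-\Pi_\pm(d)\ge\Theta_\pm(d)-4p^2\ge\tfrac{17}{16}R^2 .
\]
We add the point $d=2/3$ with $R=0$ to both lists. Any two consecutive values of $d$
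differ by at most the sum of the corresponding values of $R$. By
Lemma~\ref{lem:interpolation}, the inequality $\Pi_\pm\le\Theta_\pm$ holds on
$[2/3,\,10.039]$ in the even case and on $[2/3,\,9.052]$ in the odd case. Smaller $d$
was treated after Lemma~\ref{lem:separation}, and larger $d$ in Lemma~\ref{lem:large}.
\end{proof}

\appendix
\section{Positive supersolutions}

We recall the standard ground state representation in one dimension. Let $A\ge0$ and
$v>0$ be smooth on an interval $[x_0,x_1]$. Expanding the square and integrating by
parts gives
\begin{equation}\label{eq:gsr}
 \int A|f'|^2=\int Av^2\Bigl|\Bigl(\frac fv\Bigr)'\Bigr|^2
 -\int\frac{(Av')'}v\,|f|^2+\Bigl[A\,\frac{v'}v\,|f|^2\Bigr]_{x_0}^{x_1}.
\end{equation}
The boundary term is absent at an endpoint where $A$ or $f$ vanishes. It is
nonnegative at the left endpoint if $v'(x_0)\le0$. These are the cases used in
Section~\ref{sec:curves}. In Section~\ref{sec:sectors} we use the following
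consequence.

\begin{lemma}\label{lem:super}
Let $I\subset(0,\infty)$ be an open interval, and let $W$ be real with $r^2W$ bounded
on $I$. Suppose that $v>0$ is continuous and piecewise smooth on $I$, that
$-v''\ge Wv$ on each piece, and that all jumps of $v'$ are downward. Then
\[
 \int_I|f'|^2\ge\int_IW|f|^2\qquad\text{for all } f\in H_0^1(I).
\]
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(I)$, apply \eqref{eq:gsr} with $A=1$ on each piece. The boundary
terms at a downward jump of $v'$ add up to a nonnegative number. By Hardy's
inequality, both sides are continuous on $H_0^1(I)$, and the claim follows by density.
\end{proof}

\end{document}
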